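# Global regularity for planar chemotaxis–Navier–Stokes systems with rotational or logarithmic sensitivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-dimensional chemotaxis–Navier–Stokes system with signal consumption has a global bounded classical solution for arbitrarily large data. No structural relation between sensitivity and consumption is assumed. The sensitivity may be any bounded matrix, with Neumann, Robin or Dirichlet conditions for the signal. Under Neumann conditions it may also be as singular as $1/c$, which covers the 1971 Keller–Segel model. The proof rests on a non-concentration theorem for planar Fokker–Planck equations with large critical drift. An example shows that the result for singular sensitivities fails in every dimension $d\ge3$.

## 1. Introduction

Let $\Omega$ be a smooth bounded connected domain with outer normal $\nu$. We consider

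$$
\begin{cases}
n_t+u\cdot\nabla n=\Delta n-\nabla\cdot\big(n\,S(x,t,n,c)\nabla c\big),\\
c_t+u\cdot\nabla c=\Delta c-nf(c),\\
u_t+\kappa(u\cdot\nabla)u=\Delta u-\nabla P+n\nabla\phi,\qquad \nabla\cdot u=0,\\
(\nabla n-nS\nabla c)\cdot\nu=0\ \text{ and }\ u=0\quad\text{on }\partial\Omega .
\end{cases}\tag{1.1}
$$

Here $n$ is a cell density, $c$ is a nutrient concentration and $u$ is the fluid velocity [23]. The fluid-free system is the case $\phi=0$, $u=0$. The basic question is whether chemotaxis toward a consumed signal can create singularities.

### Previous results

For $S=I$ and $f(c)=c$, the functional $\int n\log n+\frac12\int|\nabla c|^2/c$ satisfies an entropy identity [6, 26]. It gives global smoothness in two dimensions [26, 12]. Its localized form underlies the three-dimensional partial regularity theorem of Chen and Yu [5], which was the starting point of this work. Using the same structure, Shi, Wang and Yang recently proved global regularity with Stokes coupling in $\mathbb R^3$ [20], and without fluid in bounded domains of any dimension [21].

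The entropy argument depends on an exact cancellation and on the sign of the remaining terms. It breaks down in three standard modelling situations. In each of them, to my knowledge, large-data regularity has been open even in the plane and without fluid.

1. **Rotational flux.** Bacteria swimming near surfaces lead to matrix-valued $S$ [31]. Classical solutions were known for small signals [17]. For large data, generalized solutions were known [27, 29, 10], and in convex planar domains they become smooth after a waiting time [30, 11]. Boundedness was known after changing the model, for instance to porous-medium diffusion [4] or to an elliptic signal equation [1]. The survey [16, §2] calls the regularity problem "a widely open challenge".

2. **Logarithmic sensitivity.** Keller and Segel [13] proposed $S=\chi/c$ and this choice is usually studied with $f(c)=c$. In the plane, generalized solutions were known for large data [28, 24], and classical solutions for small data [3]. According to [16, §3], "already in two-dimensional cases neither a comprehensive theory of global classical solvability nor any result on the occurrence of blow-up phenomena" was available.

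3. **Oxygen supplied through the boundary,** as in [23]. With Dirichlet data for $c$, planar classical solutions were known under a smallness condition [25], or under radial symmetry without fluid [15].

### Results

We solve all three planar problems. Let $\kappa\in\mathbb R$ and $\phi\in C^2(\overline\Omega)$, and let $f\in C^1([0,\infty))$ satisfy $f\ge0$ and $f(0)=0$. Let $K:[0,\infty)\to[0,\infty)$ be any nondecreasing function. We assume one of the following.

**(I) Bounded sensitivity.** $S\in C^2(\overline\Omega\times[0,\infty)^3;\mathbb R^{2\times2})$ and $|S|\le K(c)$. On $\partial\Omega$, either $c=c_*$ or $\partial_\nu c=a_*(c_*-c)$, where $a_*,c_*\ge0$ are smooth functions of $x$. The choice $a_*=0$ is the Neumann condition.

**(II) Singular sensitivity.** $S\in C^2(\overline\Omega\times[0,\infty)^2\times(0,\infty);\mathbb R^{2\times2})$ and $|S|\le K(c)/c$. On $\partial\Omega$, $\partial_\nu c=0$, and $c_0>0$ in $\overline\Omega$.

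Put $X=C(\overline\Omega)\times W^{1,4}(\Omega)\times L^4_\sigma(\Omega)$.

**Theorem 1.** *Let $\Omega\subset\mathbb R^2$ and assume (I) or (II). Let $(n_0,c_0,u_0)\in X$ with $n_0,c_0\ge0$, and with $c_0=c_*$ on $\partial\Omega$ in the Dirichlet case. Then (1.1) has a unique global solution*

$$(n,c,u)\in C([0,\infty);X)\cap C^{2,1}(\overline\Omega\times(0,\infty))$$

*with these initial data, and*

$$\sup_{t\ge1}\big(\|n(t)\|_\infty+\|c(t)\|_{W^{1,\infty}}+\|u(t)\|_\infty\big)<\infty .$$

*In case (II), also $c>0$ and $\sup_{t\ge1}\|\nabla\log c(t)\|_\infty<\infty$.*

The main tool concerns the linear problem

$$\rho_t=\Delta\rho-\nabla\cdot(\rho b)\ \text{ in }\Omega,\qquad(\nabla\rho-\rho b)\cdot\nu=0\ \text{ on }\partial\Omega. \tag{1.2}$$

**Theorem 2.** *Let $\Omega\subset\mathbb R^2$ and $M,\tau_0>0$. Let $b$ be a bounded measurable vector field on $\Omega\times(T-\tau_0,T)$ such that*

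$$\int_{T-\tau}^T\int_\Omega\Big(|b|^2-\frac M\tau\Big)_+dx\,dt\le M\tau\qquad\text{for all }0<\tau\le\tau_0. \tag{1.3}$$

*There are $p=p(\Omega,M)>1$ and $C=C(\Omega,M,\tau_0)$ such that every nonnegative weak solution of (1.2) on $[T-\tau_0,T]$ satisfies $\|\rho(T)\|_p\le C\|\rho(T)\|_1$.*

Condition (1.3) is invariant under parabolic scaling. The constant $M$ need not be small, nothing is assumed about $\nabla\cdot b$, and the conclusion does not depend on $\|b\|_\infty$.

For the class (II), the restriction to two dimensions is necessary.

**Theorem 3.** *Let $\Omega$ be the unit ball of $\mathbb R^d$, $d\ge3$, and let $f(c)=c$, $\phi=0$, $u=0$. There is a scalar $S\in C^2(\overline\Omega\times[0,\infty)^2\times(0,\infty))$ with $|S|\le C/c$ for which (1.1), with $\partial_\nu c=0$, has a smooth positive solution on $\overline\Omega\times[0,1)$ satisfying $n(0,t)\ge 2d/(1-t)$.*

The sensitivity in Theorem 3 is built for the purpose and depends on $(x,t,n)$. We do not settle the cases of bounded matrix-valued $S$, or of $S=\chi/c$ with constant $\chi$, in dimensions $d\ge3$.

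### Method

The functional $\int\log(1+n)$, and its combination with the Moser–Trudinger inequality, come from Winkler's theory of generalized solutions [27, 28]. Logarithmic estimates of this type go back to Nash and Moser [19, 18]. We use a rescaled version on every time scale $\tau$. It shows that, under (1.3), a fixed fraction of any mass distribution ends up outside any given set of area $\ll\tau$. A De Giorgi-type iteration for the adjoint equation turns this into higher integrability.

The signal equation alone then supplies (1.3). This is short in case (I). In case (II) it follows from a maximum principle in the variables (position, radius, time).

## 2. Proof of Theorem 2

Weak solutions are understood in the class $C_tL^2_x\cap L^2_tH^1_x$. Since $b$ is bounded, the following facts are standard [14, Ch. III].

- Problem (1.2) is uniquely solvable for $L^2$ data and preserves mass and nonnegativity.
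- The backward Neumann problem $\varphi_t+\Delta\varphi+b\cdot\nabla\varphi=0$ is uniquely solvable and obeys the maximum principle.
- For any two such solutions, $\int\rho\varphi$ is constant in time.

We use the planar Sobolev inequality in the form

$$\|\zeta\|_2\le C_0\|\nabla\zeta\|_1\qquad\text{if }|\{\zeta\ne0\}|\le|\Omega|/2. \tag{2.1}$$

It implies the following inequality of Trudinger type.

**Lemma 2.1.** *Let $C_1=eC_0^2$. If $0\le v\in H^1(\Omega)$ and $\int v\le|\Omega|/2$, then*

$$\int(e^v-1)\le10\,\exp\big(C_1\|\nabla v\|_2^2\big)\int v .$$

*Proof.* For $j\ge1$ let $a_j=|\{v>j\}|$ and $d_j=\int_{\{j<v<j+1\}}|\nabla v|^2$. Let $D=\|\nabla v\|_2^2$, and note that $a_1\le\int v$.

Applying (2.1) to $\min\{(v-j)_+,1\}$ gives $a_{j+1}\le C_0^2a_jd_j$. By the arithmetic–geometric mean inequality,

$$a_{j+1}\le a_1(C_0^2D/j)^j\le a_1(C_0^2D)^j/j!.$$

Hence

$$\int(e^v-1)\le(e-1)\int v+\sum_{j\ge0}e^{j+2}a_{j+1}\le\big(e-1+e^2e^{C_1D}\big)\int v.\qquad\square$$

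Put $Q=(M+1)e^M$ and $\tau_*=\min\{\tau_0,|\Omega|/(2Q)\}$. For a given $\tau\le\tau_*$ we write $\beta(t)=\int_\Omega(|b|^2-M/\tau)_+$, so that $\int_{T-\tau}^T\beta\le M\tau$.

**Lemma 2.2.** *There is $\varepsilon=\varepsilon(\Omega,M)\in(0,1)$ with the following property. Let $\tau\le\tau_*$, and let $I=[s_0,s_1]\subset[T-\tau,T]$ have length at least $\tau/2$. If $\rho\ge0$ solves (1.2) on $I$ with mass $1$, then*

$$\int_{\Omega\setminus F}\rho(s_1)\ge\frac\varepsilon2\qquad\text{whenever }|F|\le\frac{\varepsilon\tau}4 .$$

*Proof.* Let $k=\varepsilon/\tau$, $v=\log(1+\rho/k)$ and $H(t)=\int v$. Testing (1.2) with $1/(k+\rho)$ gives

$$H'=\int|\nabla v|^2-\int(1-e^{-v})\,b\cdot\nabla v .$$

Since $(1-e^{-v})^2\le\min\{1,v\}$, Young's inequality yields

$$H'\ge\frac12\|\nabla v\|_2^2-\frac M\tau H-\beta. \tag{2.2}$$

Suppose that $H\le Q\tau$ throughout $I$. Because $\int(e^v-1)=\tau/\varepsilon$, Lemma 2.1 gives $C_1\|\nabla v\|_2^2\ge\log\frac1{10Q\varepsilon}$ almost everywhere on $I$. Integrating (2.2), we obtain

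$$Q\tau\ge H(s_1)\ge\frac{\tau}{4C_1}\log\frac1{10Q\varepsilon}-MQ\tau-M\tau .$$

Fix $\varepsilon$ so small that this is false. Then $H(s)>Q\tau$ for some $s\in I$, and Gronwall's inequality in (2.2) gives

$$H(s_1)\ge e^{-M}Q\tau-M\tau=\tau.$$

Finally, $\log(1+z)\le\min\{\sqrt z,z\}$. Therefore, at time $s_1$,

$$\tau\le\int_F\sqrt{\rho/k}+\int_{\Omega\setminus F}\rho/k\le\sqrt{\frac{|F|\tau}\varepsilon}+\frac\tau\varepsilon\int_{\Omega\setminus F}\rho .$$

The square root is at most $\tau/2$, which proves the lemma. $\square$

*Proof of Theorem 2.* Let $E\subset\Omega$ with $0<|E|\le\tau_*$, and let $\varphi$ solve the backward problem with $\varphi(T)=\mathbf 1_E$. Set

$$\theta=1-\varepsilon/4,\qquad\Lambda=64Q/\varepsilon,\qquad\ell_j=\Lambda^j|E|,$$

and let $t_0=T$ and $t_j=T-\ell_j$ for $j\ge1$. We claim that, as long as $\ell_j\le\tau_*$,

$$\|\varphi(t_j)\|_\infty\le\theta^j,\qquad\|\varphi(t_j)\|_2^2\le4Q\,\ell_j\,\theta^{2j}. \tag{2.3}$$

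This is clear for $j=0$. Assume it for $j$, and take $\tau=\ell_{j+1}\le\tau_*$ and $I=[t_{j+1},t_j]$. By Chebyshev's inequality, the set $F=\{\varphi(t_j)>\theta^j/2\}$ has measure at most $16Q\ell_j=\varepsilon\tau/4$.

Let $\rho$ solve (1.2) on $I$, starting from an arbitrary probability density in $L^2$. By Lemma 2.2,

$$\int(\rho\varphi)(t_{j+1})=\int(\rho\varphi)(t_j)\le\theta^j\Big(1-\frac12\int_{\Omega\setminus F}\rho(t_j)\Big)\le\theta^{j+1}.$$

This proves the first bound for $j+1$.

On $I$ we have $0\le\varphi\le\theta^j$, and so

$$-\frac d{dt}\int\varphi^2=-2\int|\nabla\varphi|^2+2\int\varphi\,b\cdot\nabla\varphi\le\int\varphi^2|b|^2\le\frac M\tau\int\varphi^2+\theta^{2j}\beta .$$

Gronwall's inequality gives

$$\|\varphi(t_{j+1})\|_2^2\le e^M\theta^{2j}(4Q\ell_j+M\tau)\le Q\tau\theta^{2j}\le4Q\ell_{j+1}\theta^{2j+2}.$$

Thus (2.3) holds.

Define $\gamma\in(0,1)$ by $\theta=\Lambda^{-\gamma}$, and take the largest $j$ with $\ell_j\le\tau_*$. For a nonnegative solution $\rho$ of mass $m$,

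$$\int_E\rho(T)=\int(\rho\varphi)(t_j)\le m\theta^j\le m\,(\Lambda|E|/\tau_*)^\gamma .$$

The resulting bound is trivial if $|E|>\tau_*$. Choosing $E=\{\rho(T)>\lambda\}$ gives $|E|\le(Cm/\lambda)^{1/(1-\gamma)}$. The theorem follows for every $p\in(1,\frac1{1-\gamma})$. $\square$

## 3. Local theory and the fluid velocity

### Linear estimates

Let $\Delta_N$ be the Neumann Laplacian. Let $\Delta_c$ be the Laplacian with the homogeneous version of the boundary condition for $c$. The heat kernel $\Gamma_t$ of either operator is symmetric and nonnegative. It satisfies

$$\Gamma_t(x,y)+\sqrt t\,|\nabla_x\Gamma_t(x,y)|\le\frac Ct\,e^{-|x-y|^2/(Ct)},\qquad0<t\le1; \tag{3.1}$$

see [7]. For the Neumann kernel, put $\mathcal D_tF(x)=\int\nabla_y\Gamma_t(x,y)\cdot F(y)\,dy$.

Let $1\le p\le q\le\infty$ and $t\le1$. By (3.1), the two semigroups map $L^p$ to $L^q$ with norm at most $Ct^{-(1/p-1/q)}$. Their gradients and $\mathcal D_t$ do so with norm at most $Ct^{-1/2-(1/p-1/q)}$.

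Let $\mathcal A$ be the Stokes operator and $\mathbb P$ the Helmholtz projection. The operators $e^{-t\mathcal A}\mathbb P$ and $e^{-t\mathcal A}\mathbb P\nabla\cdot$ obey the same two bounds, respectively, for $1<p<\infty$, $p\le q\le\infty$ and all $t>0$ [8, 9]. By duality, $\|e^{-t\mathcal A}\mathbb PF\|_4\le Ct^{-3/4}\|F\|_1$.

We will also use an elementary absorption principle. Suppose $N\ge0$ is bounded on $(0,\theta]$, and $\theta$ is small depending only on $C$. Then

$$N(s)\le Ls^{-1/2}+C\int_0^s(s-s')^{-3/4}N(s')\,ds'\ \text{ on }(0,\theta]\quad\Longrightarrow\quad N(s)\le2Ls^{-1/2}. \tag{3.2}$$

To see this, multiply by $s^{1/2}$ and take the supremum.

### Local solutions

This part is standard; compare [26, Lemma 2.1]. Let $c_\sharp$ be a smooth harmonic function satisfying the boundary condition for $c$, with $c_\sharp=0$ in the Neumann case. Put

$$b=u+S\nabla c,$$

so that $n$ solves (1.2). Extend $S$ and $f$ to negative arguments where needed, and write (1.1) as

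$$
\begin{aligned}
n(t)&=e^{t\Delta_N}n_0+\int_0^t\mathcal D_{t-s}(nb)\,ds,\\
c(t)&=c_\sharp+e^{t\Delta_c}(c_0-c_\sharp)-\int_0^te^{(t-s)\Delta_c}\big(u\cdot\nabla c+nf(c)\big)\,ds,\\
u(t)&=e^{-t\mathcal A}u_0+\int_0^te^{-(t-s)\mathcal A}\mathbb P\big(n\nabla\phi-\kappa\nabla\cdot(u\otimes u)\big)\,ds.
\end{aligned}\tag{3.3}
$$

The terms $nb$, $u\cdot\nabla c+nf(c)$ and $u\otimes u$ are Lipschitz from bounded subsets of $X$ into $L^4$, $L^2$ and $L^2$, respectively. In case (II) we restrict to subsets on which $c$ is bounded away from $0$. All time singularities are at worst $(t-s)^{-3/4}$.

The contraction principle therefore gives a unique maximal solution in $C([0,T_{\max});X)$. If $T_{\max}<\infty$, then $\|(n,c,u)\|_X$ is unbounded or, in case (II), $\|1/c\|_\infty$ is unbounded.

For $t>0$ the solution is classical, by the usual bootstrap. Smoothing in (3.3) makes $n$, $u$, $\nabla u$ and $\nabla c$ Hölder continuous. Schauder theory [14, 22] then gives $c,u\in C^{2+\alpha,1+\alpha/2}$ for some $\alpha>0$. The conormal problem for $n$ gives first $n\in C^{1+\alpha,(1+\alpha)/2}$ [2], and then $n\in C^{2+\alpha,1+\alpha/2}$.

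Integration and the maximum principle yield

$$n\ge0,\qquad\int n(t)=\int n_0,\qquad0\le c\le C. \tag{3.4}$$

After shifting time slightly, we may assume that the solution is classical on $\overline\Omega\times[0,T_{\max})$. Fix $\sigma=\min\{1,T_{\max}/2\}$. It suffices to prove bounds for $t\ge\sigma$.

In Sections 3–6, constants may depend on the data and on $\sigma$. They never depend on the time under consideration, or on the variable scales $r$ and $\tau$.

**Lemma 3.1.** $\sup_{t<T_{\max}}\|u(t)\|_4<\infty$.

*Proof.* For $\lambda\ge1$ let

$$v(t)=\int_0^te^{-(t-s)(\mathcal A+\lambda)}\mathbb P(n\nabla\phi)\,ds.$$

By (3.4), $\|v\|_4\le C\lambda^{-1/4}$. The difference $z=u-v$ satisfies

$$\frac12\frac d{dt}\|z\|_2^2+\|\nabla z\|_2^2=\lambda\int v\cdot z+\kappa\int(u\cdot\nabla)z\cdot v .$$

The last term is at most $C(\|\nabla z\|_2+\|v\|_4)\|v\|_4\|\nabla z\|_2$. Fixing $\lambda$ large, we get $\frac d{dt}\|z\|_2^2+\|\nabla z\|_2^2\le C$. By the Poincaré and Ladyzhenskaya inequalities, $y(t)=\|u(t)\|_4$ then satisfies $\int_Jy^4\le C$ on every interval $J$ of length at most $1$.

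If $s$ is the left endpoint of $J$, then (3.3) gives

$$y(t)\le C(1+y(s))+C\int_s^t(t-s')^{-3/4}y(s')^2\,ds',\qquad t\in J.$$

By the Hardy–Littlewood–Sobolev inequality,

$$\|y\|_{L^{12}(J)}\le C(1+y(s))+C\|y\|_{L^4(J)}\|y\|_{L^{12}(J)}.$$

If $\|y\|_{L^4(J)}$ is below a fixed small constant, we absorb the last term. Hölder's inequality in the integral inequality then gives $\sup_Jy\le C(1+y(s))^2$.

Given $t\ge\sigma$, choose $s\in[t-\sigma,t]$ with $y(s)\le C$. Splitting $[s,t]$ into a bounded number of such intervals bounds $y(t)$. $\square$

The next two sections prove the following.

**Proposition 3.2.** *There are $M,\tau_0>0$ such that $b=u+S\nabla c$ satisfies (1.3) for every $T\in[\sigma,T_{\max})$.*

## 4. Proof of Proposition 3.2 in case (I)

Let $\tau\le\sigma/2$. On $[T-2\tau,T]$, let $h$ solve the heat equation with the boundary condition of $c$ and with $h(T-2\tau)=c(T-2\tau)$. Then $|h|\le C$, and (3.1) gives $|\nabla h|^2\le C/\tau$ on $[T-\tau,T]$.

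The function $y=h-c$ is bounded, vanishes at time $T-2\tau$ and satisfies the homogeneous boundary condition. It solves

$$y_t-\Delta y=nf(c)+\nabla\cdot(uc).$$

Test this equation with $y$. The boundary term is $0$ or $-\int_{\partial\Omega}a_*y^2\le0$, so

$$\frac12\frac d{dt}\|y\|_2^2+\|\nabla y\|_2^2\le C\|n\|_1+C\|u\|_2\|\nabla y\|_2 .$$

Hence $\int_{T-2\tau}^T\|\nabla y\|_2^2\le C\tau$. On $[T-\tau,T]$ we have

$$|b|^2\le C/\tau+C\big(|u|^2+|\nabla y|^2\big),$$

and (1.3) follows. $\square$

## 5. Proof of Proposition 3.2 in case (II)

Now $|b|\le|u|+C|\nabla\log c|$, and no positive lower bound for $c$ is known in advance. With $g=nf(c)/c\le Cn$, we have

$$c_t+u\cdot\nabla c=\Delta c-gc,\qquad\partial_\nu c=0,\qquad g\ge0,\qquad\|g\|_1+\|u\|_4\le C. \tag{5.1}$$

We first show that, at every scale, the local $L^2$ mean of $c$ is controlled by its local geometric mean.

### 5.1 A maximum principle over all scales

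Let $d_\Omega=\operatorname{diam}\Omega$. For $x\in\overline\Omega$ and $0<r\le d_\Omega$, put $\xi(y)=|y-x|/r$. Define two probability densities on $\Omega$ by

$$\alpha=\alpha_{x,r}\propto e^{-\xi},\qquad\mu=\mu_{x,r}\propto(1+\xi)^{-8}.$$

Both normalizing integrals are comparable to $r^2$. Consequently,

$$|\nabla\alpha|\le\frac\alpha r,\qquad|\nabla\mu|\le\frac{8\mu}r,\qquad\alpha\le C\mu\le\frac C{r^2},\qquad\int(\alpha+\mu)\xi\le C.$$

Write $\Omega_s=\Omega\cap B_s(x)$, and let $v_s$ be the mean of $v$ over $\Omega_s$. Since $\Omega$ is smooth and connected, $|\Omega_s|\asymp\min\{s,d_\Omega\}^2$. There is also $\lambda\ge1$ for which the Sobolev–Poincaré inequality

$$\Big(\frac1{|\Omega_s|}\int_{\Omega_s}|v-v_s|^4\Big)^{1/4}\le C\|\nabla v\|_{L^2(\Omega_{\lambda s})} \tag{5.2}$$

holds for all $x$ and $s$.

Let $\mathcal E=r^2\int\mu|\nabla v|^2$. For $s=2^jr$, the right side of (5.2) is at most $C2^{4j}\mathcal E^{1/2}$. By telescoping, the mean of $|v-v_r|$ over $\Omega_{2^jr}$ obeys the same bound. Summing over dyadic annuli gives

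$$\int\mu|v-v_r|\le C\sum_{j\ge0}2^{-8j}2^{2j}2^{4j}\mathcal E^{1/2}.$$

Therefore

$$\int\mu\,\Big|v-\int\mu v\Big|\le C\Big(r^2\int\mu|\nabla v|^2\Big)^{1/2}. \tag{5.3}$$

Define the following functions of $(x,r,t)$:

$$A=\frac12\log\int\alpha c^2,\qquad B=\int\mu\log c,$$

$$\mathcal E_A=r^2\,\frac{\int\alpha|\nabla c|^2}{\int\alpha c^2},\qquad\mathcal E_B=r^2\int\mu|\nabla\log c|^2 .$$

We claim that

$$r^2\partial_tA\le C-\tfrac12\mathcal E_A,\qquad r^2\partial_tB\ge\tfrac12\mathcal E_B-C. \tag{5.4}$$

For the first inequality, (5.1) gives

$$\frac12\frac d{dt}\int\alpha c^2\le-\int\alpha|\nabla c|^2+\frac1r\int\alpha c|\nabla c|+\frac1{2r}\int\alpha c^2|u| .$$

With $Z=\sqrt\alpha\,c$, Ladyzhenskaya's inequality yields

$$\int Z^2|u|\le\|u\|_2\|Z\|_4^2\le C\|Z\|_2\big(\|\sqrt\alpha\,\nabla c\|_2+r^{-1}\|Z\|_2\big).$$

Thus $r^2\partial_tA\le-\mathcal E_A+C\mathcal E_A^{1/2}+C$, as required.

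For the second inequality, (5.1) gives

$$\partial_tB\ge\int\mu\Big(|\nabla\log c|^2-\big(\tfrac8r+|u|\big)|\nabla\log c|-g\Big).$$

Now apply Young's inequality and $\int\mu(|u|^2+g)\le Cr^{-2}$.

**Lemma 5.1.** *$A-B\le C$ for all $x\in\overline\Omega$, $0<r\le d_\Omega$ and $0\le t<T_{\max}$.*

*Proof.* Fix $T<T_{\max}$ and consider $G=A-B$ for $t\le T$. On $\overline\Omega\times[0,T]$, the function $c$ is positive and uniformly continuous. Hence $G$ is continuous and tends to $0$ uniformly as $r\to0$. At $t=0$ we have $G\le\log(\max c(0)/\min c(0))$. It therefore suffices to bound $G$ at a maximum point $(x,r,t)$ with $r,t>0$.

At such a point $\partial_tG\ge0$. By (5.4) and (5.3),

$$\mathcal E_A+\mathcal E_B\le C,\qquad\int\mu\,|\log c-B|\le C. \tag{5.5}$$

Multiplying $c$ by a constant changes neither $G$ nor (5.5). So we may assume that $\int\alpha c^2=1$ at this point.

We next show that $\int\alpha c^2\xi\le C$. If $r=d_\Omega$, this holds because $\xi\le1$. Otherwise $r\partial_rA=r\partial_rB$, which reads

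$$\frac12\Big(\int\alpha c^2\xi-\int\alpha\xi\Big)=\int\mu\,\frac{8\xi}{1+\xi}\,(\log c-B).$$

The right side is bounded by (5.5).

By Chebyshev's inequality, there is a fixed $L\ge1$ such that $\int_D\alpha c^2\ge\frac12$ for $D=\Omega_{Lr}$. On $\Omega_{\lambda Lr}$, the quantities $\alpha$, $\mu$, $r^{-2}$ and $|D|^{-1}$ are all comparable. Thus the mean of $c^2$ over $D$ is comparable to $1$. By (5.2) and $\mathcal E_A\le C$, the mean of $c^4$ over $D$ is at most $C$.

The Paley–Zygmund inequality now gives a set $D'\subset D$ with $\int_{D'}\mu\ge1/C$ on which $c\ge1/C$. Restricting the integral in (5.5) to $D'$ yields $B\ge-C$. Since $A=0$, we conclude that $G\le C$. $\square$

### 5.2 Comparison with a caloric function

Let $T\in[\sigma,T_{\max})$ and $0<r\le r_0$, where $r_0\le\min\{d_\Omega,\sqrt\sigma/2\}$ is a small constant. Put

$$t_j=T-(4-j)r^2\quad(0\le j\le4),\qquad\omega(x)=e^{A(x,r,t_0)},\qquad h(t)=e^{(t-t_1)\Delta_N}c(t_1).$$

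Since $\alpha_{y,r}\le e^{2|x-y|/r}\alpha_{x,r}$, we have

$$\omega(y)\le e^{|x-y|/r}\omega(x),\qquad|\nabla\omega|\le\omega/r. \tag{5.6}$$

**Lemma 5.2.** *If $r_0$ is small enough, there are constants $C_2$ and $C$ such that:*

*(a) $c\le C_2\omega$ and $h\le C\omega$ on $[t_1,T]$;*

*(b) $\int\mu_{x,r}\log\big(C_2\omega/c(t_1)\big)\le C$ for all $x$;*

*(c) $h\ge\omega/C$ and $|\nabla\log h|\le C/r$ on $[t_2,T]$.*

*Proof.* (a) Let $0<s\le4r^2$. By (3.1), (5.6) and the Cauchy–Schwarz inequality,

$$\big(e^{s\Delta_N}c(t_0)\big)(x)\le\omega(x)\Big(\int\frac{\Gamma_s(x,\cdot)^2}{\alpha_{x,r}}\Big)^{1/2}\le\frac{Cr}{\sqrt s}\,\omega(x),$$

$$\|\omega\,\nabla_y\Gamma_s(x,\cdot)\|_{4/3}\le Cs^{-3/4}\omega(x).$$

In Duhamel's formula for (5.1), write $u\cdot\nabla c=\nabla\cdot(uc)$ and discard the term $-gc\le0$. Then $N(s)=\|c(t_0+s)/\omega\|_\infty$ satisfies the hypothesis of (3.2) with $L=Cr$. This gives the bound for $c$. The bound for $h$ follows from (3.1) and (5.6).

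(b) By (5.6), the integral is at most $C+A(x,r,t_0)-B(x,r,t_1)$. By (5.4), $B(x,r,t_1)\ge B(x,r,t_0)-C$. Now apply Lemma 5.1.

(c) For $r^2\le s\le3r^2$ we have $\Gamma_s(x,\cdot)\le C\mu_{x,r}$. The integrand in (b) is nonnegative. Hence Jensen's inequality and (5.6) give

$$\log h(x,t_1+s)\ge\int\Gamma_s(x,\cdot)\Big(\log(C_2\omega)-\log\frac{C_2\omega}{c(t_1)}\Big)\ge\log\omega(x)-C.$$

Finally, (a), (3.1) and (5.6) give $|\nabla h|\le C\omega/r$ on $[t_2,T]$. $\square$

**Lemma 5.3.** *If $r_0$ is small enough, then $v=\log(h/c)$ satisfies $\int_{T-r^2}^T\|\nabla v\|_2^2\,dt\le Cr^2$.*

*Proof.* The function $y=h-c$ satisfies $y(t_1)=0$, $|y|\le C\omega$ and

$$y_t-\Delta y=gc+\nabla\cdot(uc).$$

Test this equation with $y/\omega^2$. By (5.6) and Lemma 5.2(a),

$$\frac12\frac d{dt}\int\frac{y^2}{\omega^2}+\int\frac{|\nabla y|^2}{\omega^2}\le\frac2r\int\frac{|y||\nabla y|}{\omega^2}+C\int g+C\int|u|\,\frac{|\nabla y|+|y|/r}\omega .$$

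Hence $\frac d{dt}\int y^2/\omega^2\le Cr^{-2}\int y^2/\omega^2+C$, and so $\int y^2/\omega^2\le Cr^2$ on $[t_1,T]$. Since $y/h=1-e^{-v}$, Lemma 5.2(c) gives

$$\int(1-e^{-v})^2\le Cr^2\qquad\text{on }[t_2,T]. \tag{5.7}$$

Next, $\partial_\nu v=0$ and

$$v_t+u\cdot\nabla v=\Delta v-|\nabla v|^2+(2\nabla v+u)\cdot\nabla\log h+g .$$

Let $\Phi(v)=e^{-v}-1+v\ge0$. Then $\Phi'=1-e^{-v}\le1$ and $\Phi''+\Phi'=1$. By (5.7) and Lemma 5.2(c), $\|\Phi'(v)\nabla\log h\|_2\le C$. Testing the equation with $\Phi'(v)$ therefore yields

$$\frac d{dt}\int\Phi(v)+\frac12\|\nabla v\|_2^2\le C\qquad\text{on }[t_2,T]. \tag{5.8}$$

By (5.7), $a=|\{v>1\}|\le Cr^2$, which is at most $|\Omega|/2$ for small $r_0$. So (2.1) gives

$$\int(v-1)_+\le a^{1/2}\|(v-1)_+\|_2\le C_0a\|\nabla v\|_2.$$

Also, $\Phi(v)\le2(1-e^{-v})^2+(v-1)_+$ for all real $v$. Together with (5.7), this shows that

$$\int\Phi(v)\le Cr^2\big(1+\|\nabla v\|_2\big).$$

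Multiply (5.8) by $\eta^2$, where $\eta(t)=\min\{(t-t_2)/r^2,1\}$, and integrate in time. We obtain

$$\frac12\int_{t_2}^T\eta^2\|\nabla v\|_2^2\le Cr^2+C\int_{t_2}^{t_3}\eta\,\big(1+\|\nabla v\|_2\big)\le Cr^2+\frac14\int_{t_2}^T\eta^2\|\nabla v\|_2^2 .$$

Since $\eta=1$ on $[T-r^2,T]$, the lemma follows. $\square$

Take $\tau=r^2\le r_0^2$. Since $\nabla\log c=\nabla\log h-\nabla v$, on $[T-\tau,T]$ we have

$$|b|^2\le C/\tau+C\big(|u|^2+|\nabla v|^2\big).$$

Lemma 5.3 now gives (1.3). This completes the proof of Proposition 3.2. $\square$

## 6. Proof of Theorem 1

By Proposition 3.2 and Theorem 2, there is $p\in(1,2)$ with

$$\sup_{t<T_{\max}}\|n(t)\|_p<\infty.$$

Choose $q\in(2,4)$ with $1/p-1/q<1/2$. Let $t\ge\sigma$ and $s=t-\theta$, where $\theta>0$ is small and fixed.

**Step 1: the signal gradient.** Put $\Sigma=1$ in case (I), and $\Sigma=\|c(s)\|_\infty$ in case (II). On $[s,t]$ we have $\|nf(c)\|_p\le C\Sigma$. Restart (3.3) at time $s$ and use $\|u\|_4\le C$. Then $N(s')=\|\nabla c(s+s')\|_q$ satisfies the hypothesis of (3.2) with $L=C\Sigma$. Hence

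$$\|\nabla c(t)\|_q\le C\Sigma. \tag{6.1}$$

**Step 2: a lower bound for $c$ in case (II).** Apply Lemma 5.2 with $T=t$ and $3r^2=\theta$, so that $t_1=s$. Since $r$ is now fixed, $\mu_{x,r}\ge1/C$ and $\max\omega\le C\min\omega$. By parts (a) and (b), the function $w=\log(\Sigma/c)$ satisfies $\|w(s)\|_1\le C$. Moreover,

$$w_t-\Delta w=g-|\nabla w|^2-u\cdot\nabla w\le g+\tfrac14|u|^2,$$

and the right side is bounded in $L^p$. Duhamel's formula gives $w(t)\le C$, that is,

$$\min c(t)\ge C^{-1}\|c(t-\theta)\|_\infty . \tag{6.2}$$

With (6.1), this gives $\|\nabla\log c(t)\|_q\le C$. Iterating (6.2) also gives $c\ge C^{-1}e^{-Ct}$.

**Step 3: the density.** In both cases we now have $\|b\|_q\le C$. For $0<\delta\le\sigma\le t$, (3.3) gives

$$\|n(t)\|_\infty\le C\delta^{-1}\|n_0\|_1+C\delta^{1/2-1/q}\sup_{[t-\delta,t]}\|n\|_\infty .$$

Fix $\delta$ so that the last coefficient is at most $1/2$. Taking the supremum over $\sigma\le t\le T<T_{\max}$ bounds $\|n\|_\infty$ independently of $T$.

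**Step 4: conclusion.** Step 1 can now be repeated with $p=q=\infty$. This bounds $\|\nabla c\|_\infty$. In case (II), together with (6.2), it also bounds $\|\nabla\log c\|_\infty$.

Apply the formula for $u$ in (3.3) twice on time intervals of fixed length. Since $u\otimes u$ is bounded in $L^2$, we first get a bound for $\|u\|_8$, with kernel $(t-s)^{-7/8}$. Then $u\otimes u$ is bounded in $L^4$, and we get a bound for $\|u\|_\infty$, with kernel $(t-s)^{-3/4}$.

The continuation criterion of Section 3 now forces $T_{\max}=\infty$. All the upper bounds obtained are uniform in time. $\square$

## 7. Proof of Theorem 3

We prescribe a density that blows up and solve the signal equation. We then check that the drift needed to produce this density is bounded by $C|\nabla\log c|$.

**The density.** Let $r=|x|$, $-1\le t<1$ and $R=r^2+1-t$. Let $\zeta$ be a smooth radial cutoff, equal to $1$ for $r\le\frac14$ and to $0$ for $r\ge\frac12$.

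Let $Y$ be the first nonconstant radial Neumann eigenfunction of the unit ball, normalized by $Y(0)=1$. It is a multiple of $r^{1-d/2}J_{d/2-1}(jr)$, where $j$ is the first positive zero of the Bessel function $J_{d/2}$. Thus $|Y|\le1$ and $-Y_r\asymp r(1-r)$. Define

$$\psi=\zeta\log R,\qquad N=\Delta\psi+\lambda(2+Y),\qquad\Psi=\psi-\lambda Y .$$

For $r\le\frac14$,

$$\Delta\psi=\frac{2(d-2)}R+\frac{4(1-t)}{R^2}.$$

For $r\ge\frac14$, all derivatives of $\psi$ are bounded, and $\psi$ vanishes for $r\ge\frac12$. Since $d\ge3$, we can fix $\lambda$ so large that

$$N\asymp\frac1R,\qquad-N_r\asymp\frac{r(1-r)}{R^2},\qquad\Psi_r\asymp\frac{r(1-r)}R .$$

Because $N_t=\Delta\psi_t$, the function $N$ solves (1.2) with the radial drift $b=(\nabla N-\nabla\psi_t)/N$. This drift satisfies

$$|b|\le C\,\frac{r(1-r)}R\le C\Psi_r. \tag{7.1}$$

**The signal.** For $0<\epsilon<1$, let $N_\epsilon=\epsilon(\Delta\Psi-\Psi_t)+\epsilon^2\Psi_r^2$. Using $\Delta Y=-j^2Y$ and $|\Psi_{rr}|\le C/R$, we find

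$$|\partial_rN_\epsilon|\le C\epsilon\,\frac{r(1-r)}{R^2}.$$

Fix $\epsilon$ so small that $\partial_r(N-N_\epsilon)\le0$.

Let $c>0$ solve $c_t=\Delta c-Nc$, with $\partial_\nu c=0$ and $c=e^{\epsilon\Psi}$ at $t=-1$. The radial function $z=\log c-\epsilon\Psi$ solves

$$z_t=\Delta z+z_r^2+2\epsilon\Psi_rz_r-(N-N_\epsilon).$$

Its derivative $q=z_r$ vanishes for $t=-1$ and for $r\in\{0,1\}$. It satisfies

$$q_t\ge q_{rr}+\Big(\frac{d-1}r+2q+2\epsilon\Psi_r\Big)q_r+\Big(2\epsilon\Psi_{rr}-\frac{d-1}{r^2}\Big)q .$$

The last coefficient is bounded above on compact subintervals of $[-1,1)$. The maximum principle gives $q\ge0$. By (7.1),

$$c_r/c\ge\epsilon\Psi_r\ge|b|/C. \tag{7.2}$$

Hence $b=\chi\nabla c/c$ for a bounded scalar function $\chi(x,t)$.

**The sensitivity.** Let $W=(\overline\Omega\times[0,1])\setminus\{(0,1)\}$. The potential $N$ is smooth on $W$, and $c$ is bounded. By local parabolic regularity and the strong maximum principle, $c$ is smooth and positive on $W$.

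After division by $r(1-r^2)$, both $c_r/c$ and the radial component of $b$ are smooth on $W$. The first quotient is positive by (7.2). So $\chi$ is smooth on $W$.

Choose $\vartheta\in C_c^\infty((0,\infty))$ with $\vartheta(1)=1$, and set

$$S(x,t,n,c)=\frac1c\,\chi(x,t)\,\vartheta\Big(\frac n{N(x,t)}\Big),\qquad0\le t\le1 .$$

Since $N\to\infty$ as $(x,t)\to(0,1)$, the function $cS$ vanishes near every point $(0,1,n)$. It is therefore smooth and bounded on $\overline\Omega\times[0,1]\times[0,\infty)$. Extend it to $t>1$ as a bounded $C^2$ function, by higher-order reflection and a cutoff.

The pair $(N,c)$ solves (1.1) with this $S$ for $0\le t<1$, and $N(0,t)\ge2d/(1-t)$. $\square$
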